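\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.54cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\mathbf{e}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
{\Large\bf Selection of vortex-carrying invasion fronts\\ in the Ginzburg-Landau equation}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the Ginzburg-Landau equation on $\R^d$, $d\ge2$, with values in $\R^N$ and with compactly supported initial data of any size. The invasion of the unstable state is governed by a map $\alpha$ from the sphere of directions to $\R^N$. Where $\alpha\neq0$, the solution converges to the critical planar front with delay $\frac{d+2}{2}\log t$. At a nondegenerate zero of $\alpha$, it converges instead to a non-planar traveling wave that carries a topological defect, with delay $\frac{d+4}{2}\log t$. We construct these waves and prove their uniqueness. For an open and dense set of data, the two alternatives cover all directions. For a complex field in $\R^3$, a generic seed thus emits an even number of vortex lines, which grow along rays at speed 2, and every even number occurs on an open set of data.
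\end{abstract}

\section{Introduction}

The Ginzburg-Landau equation
\begin{equation}\label{GL}
A_t=\Delta A+A-|A|^2A,\qquad x\in\R^d,\quad A(t,x)\in\R^N,
\end{equation}
is the basic model for a quench into a phase with broken symmetry. The case $N=2$ is the usual complex-valued equation, and $N=1$ is the Allen-Cahn equation. A localized perturbation of the unstable state $A=0$ grows and spreads, and one would like to predict the position of the interface, its profile, and the state left behind. The \emph{marginal stability conjecture} \cite{vS} bases all three predictions on the \emph{critical front} $\be\,q_*(x\cdot\omega-2t)$, where $|\be|=|\omega|=1$ and
\begin{equation}\label{q}
q_*''+2q_*'+q_*-q_*^3=0,\qquad q_*(-\infty)=1,\qquad e^\xi q_*(\xi)=\xi+O(1)\ \text{ as }\xi\to\infty .
\end{equation}

For $d=1$ and $N=2$, stability of this front was proved in \cite{BK,EW}. Avery and Scheel \cite{AS1} sharpened the decay rates, as a step toward selection from steep data; see \cite{AHS} for a review. The general selection theorems \cite{AS2,Av} are one-dimensional and start from data near a cut-off front. In higher dimensions, positive solutions of scalar KPP equations are well understood. Extending Bramson's work \cite{Br}, G\"artner \cite{Ga} and Ducrot \cite{Du} located the front at
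\[
\sigma(t)=2t-p\log t,\qquad p=\tfrac{d+2}2,
\]
up to bounded errors. Roquejoffre, Rossi and Roussier-Michon \cite{RRR} proved convergence to the planar front, with a shift that is a Lipschitz function of the direction.

Without positivity, a topological obstruction appears when $d\geq2$. Each direction $\omega$ has to select its own phase $\be$, and these choices need not fit together continuously. We show that this happens for open sets of data. In the exceptional directions the planar front is not selected, and we identify the wave that replaces it.

We first describe these waves. Write $\xi_+=\max(\xi,0)$.

\begin{thm}[Defect fronts]\label{T1}
Let $b:\R^{d-1}\to\R^N$ be linear and onto. Then \eqref{GL} has a bounded traveling wave solution $U_b(x_1-2t,y)$, $y=(x_2,\dots,x_d)$, which is odd in $y$ and satisfies
\begin{equation}\label{Uas}
e^\xi U_b(\xi,y)=\xi_+\,by+O\big((1+|\xi|+|y|)^{3/2}\big).
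\end{equation}
It vanishes exactly where $by=0$, and $D_yU_b$ is onto there. As $|by|\to\infty$,
\begin{equation}\label{Ufar}
U_b(\xi+\log|by|,y)-\frac{by}{|by|}\,q_*(\xi)\to0\quad\text{locally uniformly in }\xi.
\end{equation}
Moreover, let $A$ be any bounded solution of \eqref{GL} for $t\le0$ with
\[
e^\xi A(t,2t+\xi,y)=\xi_+\,by+O\big((1+|t|^{1/2}+|\xi|+|y|)^{3/2}\big).
\]
Then $A(t,2t+\xi,y)=U_b(\xi,y+z)$ for some $z\in\R^{d-1}$.
\end{thm}

For $d=3$ and $N=2$, the interface of $U_b$ is a logarithmic funnel, and a vortex line runs along its axis.

Let $\Sp$ be the unit sphere of $\R^d$. We take initial data in $\X=C^1_c(\R^d,\R^N)$, with norm
\[
\|A_0\|_\X=\|A_0\|_*+\sum_{i<j}\|(x_i\partial_j-x_j\partial_i)A_0\|_*,\qquad
\|g\|_*=\sup_x e^{|x|}|g(x)|+\sup_{\omega\in\Sp}\int|x|e^{x\cdot\omega}|g(x)|\,dx .
\]
The norm $\|\cdot\|_*$ is the multidimensional analogue of the one used for the amplitude in \cite{AS1}. With $f(A)=|A|^2A$, define $\alpha=\alpha[A_0]:\Sp\to\R^N$ by
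\begin{equation}\label{alpha}
(4\pi)^{d/2}\alpha(\omega)=\int(x\cdot\omega)e^{x\cdot\omega}A_0\,dx-\int_0^\infty\!\!\int(x\cdot\omega-2s)e^{x\cdot\omega-2s}f(A(s,x))\,dx\,ds .
\end{equation}
We write $\hat\alpha=\alpha/|\alpha|$. A zero $\omega_0$ of $\alpha$ is \emph{nondegenerate} if $D\alpha(\omega_0):\omega_0^\perp\to\R^N$ is onto. Our main result is the following.

\begin{thm}[Selection]\label{T2}
Let $d\ge2$, $N\ge1$, $A_0\in\X$, and $\kappa=1/30$. Then $\alpha\in C^{1,1/2}(\Sp)$, and the solution of \eqref{GL} has the following properties.
\begin{enumerate}
\item[(i)] For all large $t$, all $\omega$ with $|\alpha(\omega)|\ge t^{-2/3}$, and all $\xi\ge-\kappa\log t$,
\[
\big|A\big(t,(\sigma(t)+\log|\alpha(\omega)|+\xi)\omega\big)-\hat\alpha(\omega)q_*(\xi)\big|\le t^{-\kappa}.
\]
\item[(ii)] Let $\omega_0$ be a nondegenerate zero of $\alpha$, and $b=\frac12D\alpha(\omega_0)$. For all large $t$ there is $z(t)\in\omega_0^\perp$ with $|z(t)|\le t^{1/5}$ such that
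\[
\big|A\big(t,(2t-\tfrac{d+4}2\log t+\xi)\omega_0+z(t)+y\big)-U_b(\xi,y)\big|\le t^{-\kappa}
\]
for all $y\in\omega_0^\perp$ with $|y|\le t^{7/20}$ and all $\xi\ge\log(1+|y|)-\kappa\log t$. This holds uniformly on compact sets of nondegenerate zeros.
\item[(iii)] For every $\delta>0$ and every compact set $K\subset\{\alpha\ne0\}$,
\[
\lim_{t\to\infty}\ \sup_{\omega\in K,\ \rho\ge\delta t}\big|A(t,\rho\omega)-\hat\alpha(\omega)\,q_*\big(\rho-\sigma(t)-\log|\alpha(\omega)|\big)\big|=0 .
\]
\end{enumerate}
\end{thm}

Call $A_0$ \emph{regular} if all zeros of $\alpha$ are nondegenerate. For regular data, a direction excluded from (i) lies within $O(t^{-2/3})$ of a zero. At the front, this angle corresponds to a distance $O(t^{1/3})\ll t^{7/20}$. Hence (i) and (ii) together describe the front in every direction. This situation is the typical one, and there is no restriction on the zero sets that can occur.

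\begin{thm}[Generic data]\label{T3}
The map $A_0\mapsto\alpha[A_0]$ is continuous from $\X$ to $C^1(\Sp,\R^N)$ and has dense range. The regular data form an open and dense subset of $\X$.
\end{thm}

\begin{corollary}\label{C}
Let $N=2$ and let $A_0$ be regular.
\begin{enumerate}
\item[(a)] If $d=3$, then $\alpha$ has $2k$ zeros for some $k\ge0$, half of index $+1$ and half of index $-1$. Fix $\delta>0$ and small disjoint cones around these directions. For large $t$ and $\delta t\le\rho\le\sigma(t)$, all zeros of $A(t,\cdot)$ on the sphere $|x|=\rho$ lie in these cones, and the degree of $A$ in each cone equals the corresponding index. Every $k$ occurs on a nonempty open set of data.
\item[(b)] If $d=2$, then $\alpha$ has no zeros. For large $t$, the winding number of $A(t,\cdot)$ on each circle $|x|=\rho\in[\delta t,\sigma(t)]$ equals that of $\alpha$. Every integer occurs on a nonempty open set of data.
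\end{enumerate}
\end{corollary}

Part (a) is a deterministic counterpart, for a single seed, of Kibble's mechanism for the formation of strings \cite{Ki}. It shows that selection of the planar front in all directions fails robustly in three dimensions.

The closest relative of $U_b$ that we know is the minimal-speed KPP wave in a Dirichlet half-space. Berestycki, Graham, Kim and Mallein \cite{BGKM} proved its uniqueness and discovered the logarithmic shift in \eqref{Ufar}. That setting corresponds to $N=1$ with the nodal set prescribed. In the whole space, positive waves of minimal speed are planar \cite{HN}. In Theorem \ref{T2}, no sign or symmetry is imposed, the defect may have any codimension, and its location is chosen by the dynamics.

We do not describe the core $|x|=o(t)$ or the profile at degenerate zeros. Nor do we determine the limit of $z(t)$, or that of $U_b$ as $\xi\to-\infty$. Density in Theorem \ref{T3} refers to the norm of $\X$, and the perturbations we use have large supports.

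\subsection{Preliminaries}

\noindent\textbf{Choice of coordinates and general approach.} Given $\omega\in\Sp$, the \emph{frame $\omega$} consists of the coordinates $\xi=x\cdot\omega-2t$ and $y=x-(x\cdot\omega)\omega$. In this frame, $v=e^\xi A$ solves
\begin{equation}\label{v}
v_t=\Delta v-e^{\xi}f(A)=\Delta v-e^{-2\xi}f(v),\qquad |v|\le Me^\xi,
\end{equation}
where $M$ bounds $|A|$. On large scales, \eqref{v} behaves like the heat equation on $\{\xi>0\}$ with a Dirichlet condition. This is the viewpoint of \cite{HNRR,NRR,RRR}. Those works use the ordering of solutions. We use instead the monotonicity of $f$, which by Kato's inequality makes the \emph{distance} between two solutions subcaloric.

The planar front corresponds to the Dirichlet solution $\xi\,\be$, and $U_b$ corresponds to $\xi\,by$. Two difficulties arise at a zero of $\alpha$. First, the leading term of $v$ vanishes, so we need an expansion whose error shrinks with $|\alpha|$. Second, the mode $\xi\,\be$ dominates $\xi\,by$ on small scales, so a single comparison argument cannot work. We therefore iterate from scale $t^{3/8}$ down to a logarithmic scale, and at each step remove this mode by moving the defect. The scheme is modeled on the large-scale regularity theory of Avellaneda and Lin \cite{AL}. Integral identities related to \eqref{alpha} appear, for the scalar equation on the line, in \cite{BBD}.

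\medskip\noindent\textbf{Outline of the paper.} Section \ref{S2} contains a priori estimates. In Section \ref{S3} we study $\alpha$ and expand the solution in the leading edge. In Section \ref{S4} we construct $U_b$, prove that it attracts nearby solutions, and obtain Theorem \ref{T1}. Theorems \ref{T2} and \ref{T3} are proved in Sections \ref{S5} and \ref{S6}.

\medskip\noindent\textbf{Additional notation.} We set $\hat x=x/|x|$, $\jb t=(1+t^2)^{1/2}$, and
\[
Q_R=\{(\tau,\xi,y):-R^2\le\tau\le0,\ |\xi|\le R,\ |y|\le R\}.
\]
Estimates containing $\eps$ hold for every small $\eps>0$, and we rename fixed multiples of $\eps$ without comment. The constants implicit in $\lesssim$ and $O(\cdot)$, and the rate $\eta>0$, may depend on $\eps$ and change from line to line. A function is \emph{subcaloric} if it is a subsolution of the heat equation.

\section{A priori estimates}\label{S2}

Since $(\partial_t-\Delta)|A|^2\le2|A|^2(1-|A|^2)$, solutions with bounded data are global and satisfy
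\begin{equation}\label{bdd}
|A|\le\max(1,\|A_0\|_\infty),\qquad|A|^2\le1+Ce^{-2t}.
\end{equation}

\begin{lemma}\label{Kato}
If $v$ and $\tilde v$ solve \eqref{v}, then $|v-\tilde v|$ and $|\partial_{y_k}v|$ are subcaloric.
\end{lemma}
\begin{proof}
The map $f$ is the gradient of a convex function. Hence $w=v-\tilde v$ and $w=\partial_{y_k}v$ both satisfy $w\cdot(w_t-\Delta w)\le0$. It follows that $(|w|^2+\eps)^{1/2}$ is subcaloric, and we let $\eps\to0$.
\end{proof}

\begin{lemma}\label{bar}
Let $w$ be subcaloric in $Q_R$ with $0\le w\le\min(E,Me^\xi)$, and let $1\le L\le R/4$. Then
\[
w\le CE(\xi_++L)/R+Me^{-L}\quad\text{in }Q_{R/2},
\]
where $C$ depends only on $d$.
\end{lemma}
\begin{proof}
Let $h$ be caloric in $Q_R\cap\{\xi>-L\}$, equal to $0$ on $\{\xi=-L\}$ and to $1$ on the rest of the parabolic boundary. Then $w\le Eh+Me^{-L}$ there. Odd reflection and the interior gradient estimate give $h\le C(\xi+L)/R$ in $Q_{R/2}$. For $\xi\le-L$ the claim is trivial.
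\end{proof}

In the frame $\omega$, put $r=|x|-2t$ and $u=r-\xi=|x|-x\cdot\omega\ge0$. We have $|y|^2\le2|x|u$ and $|\hat x-\omega|^2=2u/|x|$. If $|x|<t$, then $|r|>t$. These facts give
\begin{equation}\label{geo}
|\xi|+\jb t^{-1/2}|y|+\jb t^{1/2}|\hat x-\omega|\lesssim1+|r|+u .
\end{equation}
We set $\mathcal W=\exp(-\eta|\xi|-\eta\jb t^{-1/2}|y|)$. Since $p-\frac{d-1}2=\frac32$,
\begin{equation}\label{W}
\int\jb t^{-p}\,\mathcal W\,|\xi|^j|y|^k\,d\xi\,dy\lesssim\jb t^{(k-3)/2}.
\end{equation}
The Dirichlet heat kernel of $\{\xi>-L\}$, written in terms of $a=\xi+L$ and $a'=\xi'+L$, is
\begin{equation}\label{G}
G_t=(4\pi t)^{-d/2}e^{-|y-y'|^2/4t}\big(e^{-(a-a')^2/4t}-e^{-(a+a')^2/4t}\big)\le t^{-p}aa' .
\end{equation}

\begin{lemma}\label{apriori}
Let $A$ and $B$ solve \eqref{GL} with $\|A_0\|_*,\|B_0\|_*\le M$, and let $\delta=\|A_0-B_0\|_*$. With constants depending only on $M$ and $\eps$, and in every frame,
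\begin{align}
e^r|A-B|&\le\sup_x e^{|x|}|A_0-B_0|,\label{a1}\\
e^r|A-B|&\lesssim\delta^{1-\eps}\jb t^{-p+\eps}(1+r_+),\label{a2}\\
e^r|f(A)-f(B)|&\lesssim\delta^{1-\eps}\jb t^{-p+\eps}e^{-\eta|r|},\label{a3}\\
e^\xi|f(A)-f(B)|&\lesssim\delta^{1-\eps}\jb t^{-p+\eps}\,\mathcal W.\label{a4}
\end{align}
\end{lemma}
\begin{proof}
To estimate at a point $x$, use the frame $\hat x$, in which $\xi=r$ at that point. The function $w=e^\xi|A-B|$ is subcaloric. This gives \eqref{a1}, and hence \eqref{a2} for $t\le1$. For $t\ge1$ and $L\ge1$, we have $w\lesssim e^{-L}$ on $\{\xi\le-L\}$. By \eqref{G},
\[
w\lesssim t^{-p}(\xi_++L)\int(\xi'+L)_+\,w(0,\xi',y')\,d\xi'dy'+e^{-L}\lesssim\delta t^{-p}L(\xi_++L)+e^{-L}.
\]
The choice $L=1+p\log t+|\log\delta|$ proves \eqref{a2}.

In particular, $|A|,|B|\lesssim\min(1,(1+r_+)e^{-r})$. Since $|f(A)-f(B)|\lesssim(|A|^2+|B|^2)|A-B|$,
\[
e^r|f(A)-f(B)|\lesssim\min\big(e^r,\ \delta^{1-\eps}\jb t^{-p+\eps}e^{-r_+}\big).
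\]
For $r<0$ we use $\min(X,Y)\le X^\eps Y^{1-\eps}$, and \eqref{a3} follows. Finally, \eqref{a4} follows from \eqref{a3}, $e^\xi=e^{r-u}$, and \eqref{geo}.
\end{proof}

\section{Estimates in the leading edge}\label{S3}

\subsection{Regularity of $\alpha$}

Write $\alpha=\alpha_{\rm lin}-\alpha_{\rm nl}$ according to the two terms in \eqref{alpha}. The function $\alpha_{\rm lin}$ is smooth. The map $A_0\mapsto\alpha_{\rm lin}$ is linear and commutes with rotations, so $\|\alpha_{\rm lin}\|_{C^1}\lesssim\|A_0\|_\X$.

\begin{lemma}\label{reg}
On bounded subsets of $\X$, the map $A_0\mapsto\alpha_{\rm nl}$ is bounded in $C^{1,1/2}(\Sp)$. On such sets it is also continuous into $C^1(\Sp)$ with respect to the weaker norm $\sup e^{|x|}|A_0|$.
\end{lemma}
\begin{proof}
Let $J_A(s,\omega)=\int\xi e^\xi f(A(s,x))\,dx$, so that $(4\pi)^{d/2}\alpha_{\rm nl}=\int_0^\infty J_A\,ds$. The gradient of $J_A$ along the sphere is $\int y(1+\xi)e^\xi f(A)\,dx$. By \eqref{a4} and \eqref{W},
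\begin{equation}\label{J}
\|J_A(s)-J_B(s)\|_{C^k(\Sp)}\lesssim\delta^{1-\eps}\jb s^{(k-3)/2+\eps},\qquad k=0,1 .
\end{equation}
With $B=0$, this shows that \eqref{alpha} converges. Next take $B(t,x)=A(t,Ox)$ for a rotation $O$. Then $J_B(s,\omega)=J_A(s,O\omega)$ and $\delta\lesssim|O-I|\,\|A_0\|_\X$. Hence \eqref{J} gives
\[
\|J_A(s)\|_{C^{0,1-\eps}}\lesssim\jb s^{-3/2+\eps},\qquad\|J_A(s)\|_{C^{1,1-\eps}}\lesssim\jb s^{-1+\eps}.
\]
By interpolation, $\|J_A(s)\|_{C^{1,1/2}}\lesssim\jb s^{-5/4+\eps}$, which is integrable.

If we use \eqref{a1} instead of \eqref{a2} in the proof of \eqref{a4}, we find that $J_A(s)-J_B(s)\to0$ uniformly on $\Sp$, for each fixed $s$, as $\sup e^{|x|}|A_0-B_0|\to0$. Dominated convergence gives continuity into $C^0$. The bound in $C^{1,1/2}$ upgrades this to $C^1$.
\end{proof}

\subsection{Expansion of the solution}

We now fix $A_0\in\X$, and constants may depend on it. In the frame $\omega$, write $S=e^\xi f(A)$ and $v_0=v(0,\cdot)$. We first note that the nonlinearity absorbs all of the initial mass:
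\begin{equation}\label{mass}
\int v_0\,d\xi\,dy=\int_0^\infty\!\!\int S\,d\xi\,dy\,ds .
\end{equation}
It suffices to show that $\int|v(t)|\to0$. By \eqref{a2}, $|v|\lesssim t^{-p+\eps}(1+\xi_+)$. For fixed $\Lambda$, the integral over $\{|(\xi,y)|\le\Lambda\sqrt t\}$ is therefore $O(t^{-1/2+\eps})$. Also, $|v|$ lies below the solution of the heat equation with datum $|v_0|$. So the integral over the complement is small for large $\Lambda$, uniformly in $t\geq1$.

The important feature of the next result is that the error is small where $\alpha$ is small.

\begin{prop}\label{edge}
For all large $t$, all $\omega\in\Sp$, and $-2t\le r\le\sqrt t$,
\begin{equation}\label{exp}
\big|t^pe^rA(t,(2t+r)\omega)-r_+e^{-r^2/4t}\alpha(\omega)\big|\lesssim t^\eps\big(|\alpha(\omega)|+t^{-1/2}\big).
\end{equation}
\end{prop}
\begin{proof}
Let $L=(\log t)^2$, so that $e^{-\eta L}$ is smaller than any power of $t$. We may assume $r\ge-L$.

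\emph{Step 1.} Let $m(s)$ denote either $1$ or $|\alpha(\omega)|+\jb s^{-1/2}$. We show that if
\begin{equation}\label{Sm}
|S(s,\xi',y')|\lesssim m(s)\jb s^{-p+\eps}\,\mathcal W(s,\xi',y')
\end{equation}
in the frame $\omega$, then the left side of \eqref{exp} is $O(t^\eps m(t))$. Duhamel's formula on $\{\xi'>-L\}$, evaluated at $(\xi,y)=(r,0)$, reads
\[
v(t,r,0)=\int G_tv_0-\int_0^t\!\!\int G_{t-s}S(s)\,ds+O(e^{-L}).
\]
The integral of $G_\tau$ over $y'$ and over $\tau>0$ equals $\min(a,a')$. The times $s\in[t/2,t]$ therefore contribute $O(Lt^{-p+\eps}m(t))$.

For $s\le t/2$, put $\tau=t-s$. By \eqref{G},
\[
G_\tau=(4\pi)^{-d/2}\tau^{-p}aa'e^{-a^2/4\tau}\,\Theta,\qquad\Theta=e^{-(a'^2+|y'|^2)/4\tau}\,\frac{\sinh(aa'/2\tau)}{aa'/2\tau}.
\]
Since $a=r+L\lesssim\sqrt t$, we have $\Theta\le e^{a^2/4\tau}\lesssim1$. Taylor expansion then gives $|\Theta-1|\lesssim(a'^2+|y'|^2)/t$ for all $a',y'$. Hence
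\[
G_{t-s}=(4\pi)^{-d/2}t^{-p}aa'\Big[e^{-a^2/4t}+O\Big(\frac{s+a'^2+|y'|^2}t\Big)\Big].
\]
By \eqref{Sm} and \eqref{W}, the remainder contributes at most
\[
Ct^{-p-1}aL^3\Big(1+\int_0^{t}m(s)\jb s^{-1/2+\eps}ds\Big)\lesssim t^{-p+\eps}m(t).
\]
The main term is $(4\pi)^{-d/2}t^{-p}ae^{-a^2/4t}$ times
\[
\int_{\xi'>-L}(\xi'+L)v_0-\int_0^{t/2}\!\!\int_{\xi'>-L}(\xi'+L)S .
\]
Extending these integrals to all $\xi'$ and all $s>0$ costs $O(t^{-1/2+\eps}m(t))$. By \eqref{mass} and \eqref{alpha}, the extended expression equals $(4\pi)^{d/2}\alpha(\omega)$. Finally, $ae^{-a^2/4t}=r_+e^{-r^2/4t}+O(L)$ and $|\alpha(\omega)|\lesssim m(t)$. This completes Step 1.

\emph{Step 2.} By \eqref{a4}, the bound \eqref{Sm} holds with $m=1$. Step 1 then gives
\[
t^pe^r|A(t,x)|\lesssim\sqrt t\,|\alpha(\hat x)|+t^\eps\qquad\text{for }r\le\sqrt t.
\]
In the frame $\omega$, consider the cylinder $Q_{\sqrt t/2}$ with top at time $t$. On it, $u=O(1)$ and $|\hat x-\omega|\lesssim t^{-1/2}$. Since $\alpha$ is Lipschitz, $|v|\lesssim t^{-p+1/2+\eps}(|\alpha(\omega)|+t^{-1/2})$ there. We apply Lemma \ref{bar} and evaluate at $y=0$. As $\omega$ is arbitrary, this yields
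\[
e^r|A(t,x)|\lesssim t^{-p+\eps}\big(|\alpha(\hat x)|+t^{-1/2}\big)(1+r_+)\qquad\text{for }|r|\le\sqrt t/4 .
\]
Arguing as for \eqref{a3}, we obtain
\[
e^r|f(A)|\lesssim\big(|\alpha(\hat x)|+\jb t^{-1/2}\big)\jb t^{-p+\eps}e^{-\eta|r|}.
\]
For $|r|\ge\sqrt t/4$, and for bounded $t$, this bound follows directly from \eqref{a3} after decreasing $\eta$. Now use $|\alpha(\hat x)|\le|\alpha(\omega)|+C|\hat x-\omega|$ and \eqref{geo}. We obtain \eqref{Sm} with $m=|\alpha(\omega)|+\jb s^{-1/2}$, and Step 1 gives \eqref{exp}.
\end{proof}

\section{Estimates near the front --- proof of Theorem \ref{T1}}\label{S4}

In this section $R$ is large and $L=(\log R)^2$. Constants depend only on the bounds in the hypotheses and on upper and lower bounds for the singular values of $b$.

\subsection{Planar fronts}

\begin{lemma}\label{planar}
Let $V$ solve \eqref{v} in $Q_R$ with $|V-\xi_+\be|\le E$, where $|\be|=1$ and $E\ge1$. Then
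\[
|V-e^\xi q_*(\xi)\be|\lesssim E(\xi_++L)/R\quad\text{in }Q_{R/2}.
\]
\end{lemma}
\begin{proof}
The function $e^\xi q_*\be$ solves \eqref{v} and equals $\xi_+\be+O(1)$. Apply Lemmas \ref{Kato} and \ref{bar} to the difference.
\end{proof}

\subsection{Construction of $U_b$}

\begin{prop}\label{exist}
There is a stationary solution $V_b=e^\xi U_b$ of \eqref{v}, odd in $y$, which satisfies \eqref{Uas} and \eqref{Ufar} and has the zero set described in Theorem \ref{T1}. In addition,
\begin{equation}\label{grad}
|D_yV_b-\xi_+b|\lesssim R^{3/4}\qquad\text{for }|\xi|,|y|\le R .
\end{equation}
\end{prop}
\begin{proof}
The equation is invariant under orthogonal maps of $y$ and of $A$, and we can take $V_b$ constant along $\ker b$. So we may assume $y\in\R^N$ and $by=(b_1y_1,\dots,b_Ny_N)$ with all $b_j>0$.

\emph{A subsolution.} Let $\rho=(1+\xi^2+|y|^2)^{1/2}$. For $\xi\ge0$, let $\psi=(\rho+K\xi)^{1/2}$. We have $\Delta\rho\le(N+1)/\rho$, $\partial_\xi\psi^2\ge K$, and $\psi^2\le(1+K)\rho$. Therefore
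\[
y_j^{-1}\Delta(y_j\psi)\le\psi^{-3}\Big[\tfrac12(N+3)(1+K)-\tfrac14K^2\Big]\le-\rho^{-3/2}
\]
for a suitable large $K$, which we fix. Set $w_j=b_jy_j(\xi-\Lambda\psi)_+$ for $\xi\ge0$, and $w_j=0$ for $\xi<0$. On the support of $w$ we have $\xi\ge\Lambda\rho^{1/2}$. For large $\Lambda$, it follows that $w_j\le e^\xi\tanh(y_j/\sqrt2)$ for $y_j\geq0$.

\emph{Solutions in balls.} Let $V$ minimize $\int\frac12|\nabla V|^2+\frac14e^{-2\xi}|V|^4$ on a ball centered at the origin, with boundary values $w$. The functional is strictly convex, so $V$ is unique. Hence $V_j$ is odd in $y_j$ and even in the other $y_k$. It solves $\Delta V_j=PV_j$ with $P=e^{-2\xi}|V|^2\ge0$.

We apply the maximum principle four times in $\{y_j>0\}$. First, $V_j\ge0$. Second, $\Delta V_j\ge e^{-2\xi}V_j^3$, and $e^\xi\tanh(y_j/\sqrt2)$ satisfies this relation with equality. Thus $V_j\le e^\xi\tanh(y_j/\sqrt2)$, and in particular $V_j\le y_j$ for $\xi\le0$. Third, $V_j$ is subharmonic, so $V_j\le y_j(b_j\xi+1)$ for $\xi\ge0$. This gives $P\le C\rho^4e^{-2\xi}$, with $C$ independent of $\Lambda$. Fourth, where $w_j>0$ and for large $\Lambda$,
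\[
\Delta w_j\ge\Lambda b_jy_j\rho^{-3/2}\ge Cb_jy_j\rho^5e^{-2\Lambda\rho^{1/2}}\ge Pw_j ,
\]
so that $V_j\ge w_j$.

Letting the radius tend to infinity along a subsequence, we obtain an entire solution $V_b$ with the same symmetries and with
\[
w_j\le(V_b)_j\le\min\big(e^\xi,\ y_j(b_j\xi_++1)\big)\qquad\text{for }y_j\ge0 .
\]
Hence $U_b$ is bounded and \eqref{Uas} holds. By the strong maximum principle and Hopf's lemma, $(V_b)_j>0$ for $y_j>0$, and $\partial_{y_j}(V_b)_j>0$ at $y_j=0$. At $y=0$ the matrix $D_yV_b$ is diagonal by symmetry. This proves the statements about zeros.

\emph{The far field.} Let $\mu=|by_0|$ be large and $R=\mu^{3/4}$. By \eqref{Uas},
\[
e^\xi U_b(\xi+\log\mu,y_0+y)=\xi_+\,by_0/\mu+O(\mu^{1/2})\quad\text{on }Q_R.
\]
Lemma \ref{planar} gives \eqref{Ufar}.

\emph{The gradient.} Since $V_b\cdot\Delta V_b\ge0$ and $|V_b|\lesssim\rho^2$, Caccioppoli's inequality bounds the mean of $|\nabla V_b|^2$ over the ball of radius $8R$ by $CR^2$. The function $|\partial_{y_k}V_b|$ is subharmonic, so it is $O(R)$ on $Q_{2R}$. It is also $O(e^\xi)$, because $\nabla U_b$ is bounded. Lemma \ref{bar} yields $|D_yV_b|\lesssim\xi_++L$ on $Q_R$. This proves \eqref{grad} for $\xi\le R^{3/4}$.

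Around a point with $\xi\ge R^{3/4}$, take the ball of radius $\frac12R^{3/4}$. There $V_b-\xi by=O(R^{3/2})$, and its Laplacian is $O(R^6e^{-R^{3/4}})$. The interior gradient estimate gives \eqref{grad}.
\end{proof}

\subsection{Attraction to $U_b$}

\begin{prop}\label{rigid}
Let $V$ solve \eqref{v} in $Q_R$ with $|V-V_b|\le C_0R^{3/2}$, where $C_0\ge1$. If $R$ is large, there is $z\in(\ker b)^\perp$ with $|z|\lesssim R^{1/2}$ such that, in $Q_{R/4}$,
\begin{equation}\label{rig}
|V(\tau,\xi,y+z)-V_b(\xi,y)|\lesssim R^{-1/4}L^3(1+\xi_+)\big(1+|\tau|^{1/2}+|\xi|+|y|\big)^{3/4}.
\end{equation}
\end{prop}
\begin{proof}
Let $\theta\le1/16$ be chosen below. Put $r_j=\theta^jR$ and $E_j=C_0r_j^{7/4}R^{-1/4}$, and let $J$ be the first index with $r_J<L^2$. We construct $z_0=0,z_1,\dots,z_J\in(\ker b)^\perp$ such that $W_j=V(\tau,\xi,y+z_j)-V_b(\xi,y)$ satisfies
\begin{equation}\label{ind}
\sup_{Q_{r_j}}|W_j|\le E_j,\qquad|z_{j+1}-z_j|\lesssim E_j/r_j .
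\end{equation}
The first bound holds for $j=0$. Suppose it holds for some $j<J$, and write $r,E,W$ for $r_j,E_j,W_j$. In the following step, constants do not depend on $\theta$.

Since $E\le C_0r^{3/2}$, both solutions are $O(r^2)$ in $Q_r$. Recall that $r\ge L^2$ and that $e^{-L}$ is smaller than any power of $R$. Lemmas \ref{Kato} and \ref{bar} give
\begin{equation}\label{layer}
|W|\lesssim EL/r+e^{-L}\lesssim E/L\qquad\text{in }Q_{r/2}\cap\{\xi\le L\}.
\end{equation}
In $Q_{r/2}\cap\{\xi>L\}$ we have $|W_\tau-\Delta W|\lesssim r^6e^{-2L}$. Let $h$ be caloric in this set, equal to $0$ on $\{\xi=L\}$ and to $W$ on the rest of the parabolic boundary. Then $|h|\le E$, and
\[
|W-h|\lesssim E/L+r^8e^{-2L}\lesssim E/L.
\]
Extend $h$ by odd reflection across $\{\xi=L\}$, and set $a=\partial_\xi h(0,L,0)$. Interior estimates give $|a|\lesssim E/r$ and $h=(\xi-L)a+O(\theta^2E)$ in $Q_{2\theta r}\cap\{\xi\ge L\}$. Together with \eqref{layer}, this shows
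\[
W=\xi_+a+O\big((\theta^2+L^{-1})E\big)\qquad\text{in }Q_{2\theta r}.
\]

We now remove the term $\xi_+a$ by a translation. Since $b$ is onto, there is $\zeta\in(\ker b)^\perp$ with $b\zeta=a$. It satisfies $|\zeta|\lesssim E/r\lesssim r^{1/2}$, so $|\zeta|\le\theta r$ for large $R$. By \eqref{grad},
\[
V_b(\xi,y+\zeta)-V_b(\xi,y)=\xi_+a+O(r^{-1/4}E)\qquad\text{in }Q_{2\theta r}.
\]
With $z_{j+1}=z_j-\zeta$, we conclude that
\[
\sup_{Q_{\theta r}}|W_{j+1}|\le C\big(\theta^2+L^{-1}+r^{-1/4}\big)E .
\]
Fix $\theta$ with $C\theta^2\le\frac12\theta^{7/4}$. For large $R$, the right side is at most $\theta^{7/4}E=E_{j+1}$. This proves \eqref{ind}.

Let $z=z_J$. Summing a geometric series gives $|z-z_j|\lesssim E_j/r_j$, and in particular $|z|\lesssim R^{1/2}$. We have $|D_yV_b|\lesssim r_j$ on $Q_{r_j}$. Hence \eqref{ind} implies $|V(\tau,\xi,y+z)-V_b|\lesssim E_j$ on $Q_{r_j/2}$, for every $j\le J$. By Lemma \ref{bar}, this difference is
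\[
O\big((\xi_++L)r_j^{3/4}R^{-1/4}\big)\quad\text{on }Q_{r_j/4}.
\]
Given a point of $Q_{R/4}$, take the largest $j\le J$ for which $Q_{r_j/4}$ contains it. Then $r_j\lesssim L^2+|\tau|^{1/2}+|\xi|+|y|$, and \eqref{rig} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By Proposition \ref{exist}, only uniqueness remains. Proposition \ref{rigid} applies to $V=e^\xi A$ for every large $R$, and gives shifts $z_R$. Evaluate \eqref{rig} at $(\tau,\xi,y)=(0,|z_R|,0)$, where $V_b=0$. Using the assumed asymptotics of $V$, we find
\[
|z_R|\,|bz_R|\lesssim(1+|z_R|)^{7/4}.
\]
Since $z_R\perp\ker b$, the shifts are bounded. Letting $R\to\infty$ along a subsequence in \eqref{rig}, we see that a translate of $V$ equals $V_b$.
\end{proof}

\section{Front selection --- proof of Theorem \ref{T2}}\label{S5}

The regularity of $\alpha$ was proved in Lemma \ref{reg}. For (i) and (ii), we consider
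\[
V(\tau,\xi,y)=e^\xi A\big(t+\tau,\ (\sigma(t)+\log\mu+2\tau+\xi)\omega+y\big)\qquad\text{on }Q_R,
\]
where $t^{-1}\le\mu\lesssim1$ and $R\in\{t^{1/4},t^{3/8}\}$. This function solves \eqref{v}. At the corresponding points $(t+\tau,x)$ we have $u=O(R^2/t)$, $r=\xi+O(\log t)$, and $e^\xi=\mu^{-1}t^pe^{r-u}$. Proposition \ref{edge} therefore gives
\begin{equation}\label{Vexp}
\mu V=\big(\xi_++O(R^3/t+\log t)\big)\alpha(\hat x)+O\big(t^\eps(|\alpha(\hat x)|+t^{-1/2})\big),\qquad\hat x=\omega+\frac y{2t}+O\Big(\frac{R^3}{t^2}\Big).
\end{equation}
For $\xi\ge R/4$, both terms on the left sides of (i) and (ii) are smaller than any power of $t$, by \eqref{a2}, \eqref{q} and \eqref{Uas}. We may thus assume $\xi\le R/4$.

\subsection{Convergence to the planar front}

Take $\mu=|\alpha(\omega)|\ge t^{-2/3}$ and $R=t^{1/4}$. Then $\alpha(\hat x)=\alpha(\omega)+O(t^{-3/4})$. By \eqref{Vexp},
\[
V=\xi_+\hat\alpha(\omega)+O(t^\eps+t^{-1/2+\eps}/\mu)=\xi_+\hat\alpha(\omega)+O(t^{1/6+\eps}).
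\]
Lemma \ref{planar} bounds the left side of (i) by $Ct^{-1/12+\eps}(1+\xi_+)e^{-\xi}$. For $\xi\ge-\kappa\log t$, this is $O(t^{\kappa-1/12+\eps})$. Since $2\kappa<1/12$, part (i) follows.

\subsection{Convergence to the defect front}

Take $\omega=\omega_0$, $\mu=t^{-1}$, and $R=t^{3/8}$. Since $\alpha\in C^{1,1/2}$ and $\alpha(\omega_0)=0$,
\[
t\,\alpha(\hat x)=by+O\big(R^3/t+R^{3/2}t^{-1/2}\big).
\]
Inserting this in \eqref{Vexp}, we obtain on $Q_R$
\[
V=\xi_+by+O\big(R^4/t+R^{5/2}t^{-1/2}+Rt^\eps+t^{1/2+\eps}\big)=\xi_+by+O(t^{1/2+\eps}).
\]
Because $R^{3/2}=t^{9/16}$, \eqref{Uas} shows that Proposition \ref{rigid} applies. It gives $z(t)=O(t^{3/16})$ and bounds the left side of (ii) by
\[
Ct^{-3/32+\eps}e^{-\xi}(1+\xi_+)(1+|\xi|+|y|)^{3/4}.
\]
For $\xi\ge\log(1+|y|)-\kappa\log t$, this is $O(t^{\kappa-3/32+\eps})$. Since $2\kappa<3/32$, part (ii) follows. All constants are uniform when the singular values of $b$ stay in a compact subset of $(0,\infty)$.

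\subsection{Convergence in the wake}

We have to show that disturbances from the core and from the defects cannot invade the wake at positive speed. We use the following Liouville property, which rests on the energy flux inequality exploited in \cite{GS}.

\begin{lemma}\label{Liou}
Let $A$ be a bounded solution of \eqref{GL} for $s\le0$. Let $\be\in\R^N$ and $\nu\in\R^d$ be unit vectors, and let $c>0$. If $|A-\be|^2\lesssim e^{-\frac c2(x\cdot\nu-cs)}$ for all $s\le0$ and $x\in\R^d$, then $A\equiv\be$.
\end{lemma}
\begin{proof}
By parabolic estimates, the energy density $\mathcal E=\frac12|\nabla A|^2+\frac14(1-|A|^2)^2$ is bounded and obeys the same exponential bound. Let $x'$ be the component of $x$ orthogonal to $\nu$. Put $\lambda=c/4$ and $\varphi=\exp(\lambda(x\cdot\nu-cs)-\lambda\jb{x'})$. Then $I(s)=\int\mathcal E\varphi\,dx$ is bounded for $s\le0$. Since $|\nabla\varphi|^2\le2\lambda^2\varphi^2$,
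\[
I'=-\lambda cI-\int|A_s|^2\varphi-\int A_s\cdot(\nabla\varphi\cdot\nabla)A\le(\lambda^2-\lambda c)I .
\]
As $\lambda<c$, boundedness as $s\to-\infty$ forces $I\equiv0$. So $A$ is constant in space, and it equals $\be$ by the hypothesis.
\end{proof}

Let $\Sigma(s)=\sigma(s)-\frac\kappa2\log s$, and let $K'$ be a compact neighborhood of $K$ on which $\alpha\ne0$. By (i), statement (iii) holds in the region $\rho\ge\Sigma(t)$. Also by (i),
\begin{equation}\label{lay}
A(s,x)-\hat\alpha(\hat x)\to0\ \text{ as }s\to\infty,\ \text{ uniformly for }\hat x\in K',\ \big||x|-\Sigma(s)\big|\le\tfrac\kappa4\log s .
\end{equation}
Consider a sequence of points $(t_*,x_*)$ with $x_*=\rho\,\omega_*$, $\omega_*\in K$, $\delta t_*\le\rho\le\Sigma(t_*)$, and $t_*\to\infty$. It remains to show that $A(t_*,x_*)-\hat\alpha(\omega_*)\to0$. Below, $o(1)$ refers to this sequence.

Fix $\vartheta\in(0,\frac12)$ so small that $|x-x_*|\le\vartheta\rho$ implies $\hat x\in K'$ and $|\hat\alpha(\hat x)-\hat\alpha(\omega_*)|\le\frac14$. Set $c=\vartheta\delta/2$ and $\ell(s)=\frac12\vartheta\rho+c(t_*-s)$, so that $\ell(s)\le\vartheta\rho$ for $s\geq0$. Define
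\[
\mathcal D=\{(s,x):1\le s\le t_*,\ |x-x_*|\le\ell(s),\ |x|\le\Sigma(s)\}.
\]
On $\mathcal D$ we have $2s\ge|x|\ge\rho/2$. Its parabolic boundary consists of a front part, where $|x|=\Sigma(s)$, and a lateral part, where $|x-x_*|=\ell(s)$.

\emph{Step 1: a conditional estimate.} Let $(t_1,x_1)\in\mathcal D$ and $\be=\hat\alpha(\hat x_1)$. Suppose that $|A-\hat\alpha(\omega_*)|\le\frac12$ on $\mathcal D\cap\{s<t_1\}$. We claim that
\begin{equation}\label{cond}
|A-\be|^2\le o(1)+C\frac{|x-x_1|^2}{\rho^2}+Ce^{-\frac c2(\ell(s)-|x-x_*|)}\qquad\text{on }\mathcal D\cap\{s\le t_1\}.
\end{equation}
The assumption gives $A\cdot\be>0$. By \eqref{bdd}, $w=1-A\cdot\be$ therefore satisfies
\[
w_s-\Delta w=(|A|^2-1)A\cdot\be\le Ce^{-2s}.
\]
On the lateral part, $w\le C$. On the front part, \eqref{lay} gives
\[
w\le o(1)+\tfrac12|\hat\alpha(\hat x)-\be|^2\le o(1)+C|x-x_1|^2/\rho^2.
\]
With $k=2d/c$, the function $\chi=\exp\big(\frac c2\big(\sqrt{k^2+|x-x_*|^2}-\ell(s)\big)\big)$ satisfies $\chi_s\ge\Delta\chi$. It is at least $1$ on the lateral part. The maximum principle yields
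\[
w\le o(1)+C\big(e^{-\rho/2}-e^{-2s}\big)+C\,\frac{|x-x_1|^2+2ds}{\rho^2}+C\chi .
\]
Since $s/\rho^2=o(1)$ and $|A-\be|^2\le2w+o(1)$, this proves \eqref{cond}.

\emph{Step 2: the condition holds.} We show that eventually $|A-\hat\alpha(\omega_*)|<\frac12$ on $\mathcal D$. Otherwise, along a subsequence, let $(t_1,x_1)$ be an earliest point of $\mathcal D$ where this fails. Then Step 1 applies, and $|A(t_1,x_1)-\be|\ge\frac14$. By \eqref{lay}, $\Sigma(t_1)-|x_1|\to\infty$. By \eqref{cond}, $\ell(t_1)-|x_1-x_*|$ stays bounded.

Translate $(t_1,x_1)$ to the origin. Pass to a subsequence along which the solutions converge locally uniformly, and along which $\be$ and $\nu=(x_*-x_1)/|x_*-x_1|$ converge. By \eqref{cond} and boundedness, the limit satisfies the hypothesis of Lemma \ref{Liou}. But it differs from $\be$ at the origin, a contradiction.

We may now use \eqref{cond} with $(t_1,x_1)=(t_*,x_*)$. Since $\ell(t_*)\to\infty$, it gives $A(t_*,x_*)-\hat\alpha(\omega_*)\to0$. This completes the proof of Theorem \ref{T2}. \qed

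\section{Generic data --- proof of Theorem \ref{T3}}\label{S6}

Continuity follows from Lemma \ref{reg} and the bound on $\alpha_{\rm lin}$. Maps with only nondegenerate zeros form an open subset of $C^1(\Sp,\R^N)$, so the regular data form an open set.

For the density statements, let $h\in C^1(\Sp,\R^N)$, and fix a nonzero bump function $\chi\ge0$ supported in $[0,1]$. Consider the shells
\[
P_R(x)=c_R\,\chi(|x|-R)\,h(\hat x),\qquad c_R^{-1}=(4\pi)^{-d/2}\int(x\cdot\omega)e^{x\cdot\omega}\chi(|x|-R)\,dx .
\]
By Laplace's method, $c_R$ is comparable to $R^{-(d+1)/2}e^{-R}$. Hence, as $R\to\infty$,
\[
\|P_R\|_\X\le C\|h\|_{C^1},\qquad\sup e^{|x|}|P_R|\to0 .
\]
The function $\alpha_{\rm lin}[P_R]$ is the convolution of $h$ with an approximate identity on $\Sp$ that commutes with rotations. It therefore converges to $h$ in $C^1$. By Lemma \ref{reg}, $\alpha_{\rm nl}[A_0+P_R]\to\alpha_{\rm nl}[A_0]$ in $C^1$. Thus, for every $A_0\in\X$,
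\[
\alpha[A_0+P_R]\to\alpha[A_0]+h\quad\text{in }C^1(\Sp).
\]
Taking $A_0=0$ shows that the range is dense. For general $A_0$, smooth approximation and Sard's theorem provide an $h$, arbitrarily small in $C^1$, such that $\alpha[A_0]+h$ has only nondegenerate zeros. For large $R$, the datum $A_0+P_R$ is then regular and lies within $C\|h\|_{C^1}$ of $A_0$. \qed

\begin{proof}[Proof of Corollary \ref{C}]
If $d=3$, the zeros of $\alpha$ are isolated and have index $\pm1$. The indices sum to zero, since $\hat\alpha$ maps the complement of small discs around the zeros to the circle. If $d=2$, nondegenerate zeros are impossible.

In both cases, the statements about $A$ follow from Theorem \ref{T2}(iii) and homotopy invariance of the degree. Indeed, for $\omega\in K$ and $\rho\le\sigma(t)$, the factor $q_*$ there is bounded away from zero.

For $d=3$, let $\zeta$ be a stereographic coordinate on $\Sp$, and choose $2k$ distinct points $a_j,a_j'$. The smooth map
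\[
h=(1+|\zeta|^2)^{-k}\prod_{j=1}^k(\zeta-a_j)\overline{(\zeta-a'_j)}
\]
has exactly $2k$ zeros, all nondegenerate. For $d=2$, take $h(\omega)=\omega^n$, viewing $\omega$ as a complex number. By Theorem \ref{T3}, the data for which $\alpha$ is $C^1$-close to $h$ form a nonempty open set.
\end{proof}

\end{document}
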